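\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\newcommand{\TV}{d_{\operatorname{TV}}}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}

\title{Sharp volume gap theorems for immortal Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if the volume of an immortal Ricci flow on a closed manifold is $o(t^{1/6})$, then the fundamental group is virtually abelian. No curvature, diameter, or noncollapsing condition is assumed, and the rate is sharp in every dimension $n\ge3$. More generally, every flow with volume exponent below $1/2$ has virtually nilpotent fundamental group, and its exponent is at least that of the homogeneous flows on the corresponding nilmanifold. As an application, a closed Type~III flow with volume $o(t^{1/6})$ converges to a flat metric.
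\end{abstract}

\section{Introduction}

A Ricci flow $(M^n,g_t)$ is called immortal if it is defined for all $t\in[0,\infty)$, and it is of Type~III if, in addition, $|{\Rm}|\le C/t$. Throughout this article, $M$ is closed and connected, and
\[
V(t):=\Vol(M,g_t).
\]
One always has $V(t)=O(t^{n/2})$. At the other extreme are the Ricci-flat metrics, for which $V$ is constant and $\pi_1(M)$ is virtually abelian by Cheeger--Gromoll \cite{CG71}. Among the locally homogeneous flows in dimension three, the next rates are $t^{1/6}$ for Nil and $t^{1/2}$ for Sol.

The long-time behavior of collapsing flows has mostly been studied under curvature assumptions. A classical gap theorem says that $M$ is almost flat if $t|{\Rm}|$ is eventually smaller than a dimensional constant; see \cite[Chapter 8]{CLN06}. Guzhvina \cite{Gu08} showed that the flow from an almost flat metric converges to a flat one when the fundamental group is virtually abelian. Lott \cite{Lo07,Lo10} and Huang \cite{Hu19} studied the blowdown limits of Type~III flows, mainly when the diameter is $O(\sqrt t)$. In dimension three, the Type~III bound always holds by Bamler \cite{Bam18}, and Lott \cite{Lo26} recently determined the asymptotics of every immortal flow on a flat, Nil, or Sol manifold. In higher dimensions the bound already fails for a Ricci-flat K3 surface. The structure theory in \cite{Bam20b} needs no curvature bound, but it describes noncollapsed limits, whereas a flow with $V(t)=o(t^{n/2})$ collapses everywhere at the scale $\sqrt t$.

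We consider the gap problem for the volume alone: how slowly can $V$ grow if the conclusion of the Cheeger--Gromoll theorem fails? The answer is the same in all dimensions $n\ge 3$.

\begin{Theorem}\label{Thm:gap}
Let $(M^n,g_t)$ be an immortal Ricci flow on a closed manifold. If
\[
V(t)=o(t^{1/6})\quad\text{ as }\quad t\to\infty,
\]
then $\pi_1(M)$ is virtually abelian.
\end{Theorem}

\noindent\emph{Remarks.}
\begin{enumerate}[(1)]
\item The product of a Heisenberg $3$-manifold and a flat torus has a flow with $V(t)\sim ct^{1/6}$. Thus $o$ cannot be replaced by $O$.
\item Since $V'=-\int R\,dg_t$, we also obtain a sharp scalar curvature gap: if $R\ge -c/t$ for some $c<1/6$ and all large $t$, then $\pi_1(M)$ is virtually abelian.
\end{enumerate}

Theorem \ref{Thm:gap} follows from two results that cover all exponents below $1/2$. The first is sharp for the product of a Sol manifold and a flat torus.

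\begin{Theorem}\label{Thm:nilpotent}
Let $(M^n,g_t)$ be an immortal Ricci flow on a closed manifold. If
\[
\liminf_{t\to\infty}\frac{\log V(t)}{\log t}<\frac12,
\]
then $\pi_1(M)$ is virtually nilpotent.
\end{Theorem}

In this situation, a finite index subgroup of $\pi_1(M)$ is a lattice in a simply connected nilpotent Lie group $G$, which is unique up to isomorphism \cite[Chapter II]{Ra72}. We call $G$ the Malcev group of $M$. It is abelian exactly when $\pi_1(M)$ is virtually abelian.

\begin{Theorem}\label{Thm:exponent}
Let $(M^n,g_t)$ be an immortal Ricci flow on a closed manifold with $V(t)=O(t^a)$ for some $a<1/2$. Suppose that the Malcev group $G$ is not abelian. Then for every left-invariant metric $h$ on $G$ there is a $c>0$ such that
\[
V(t)\ge c\,t^{v(h)}\quad\text{ for all }t\ge1,\qquad\text{ where }\quad v(h):=\frac{R_h^2}{2|{\Ric_h}|^2}\ge\frac16.
\]
\end{Theorem}

\noindent\emph{Remarks.}
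\begin{enumerate}[(1)]
\item The exponent $v(G):=\sup_h v(h)$ is optimal. Left-invariant flows on $G$ are immortal \cite{La11} and satisfy $R'=2|{\Ric}|^2\ge R^2/v(G)$. Hence $R\ge -v(G)/t$, and their compact quotients have $V(t)=O(t^{v(G)})$. So if $\Gamma$ is a lattice in $G$ and $v(G)\le 1/2$, then $v(G)$ is the least value of $\limsup\log V/\log t$ among all immortal flows on all closed manifolds with fundamental group $\Gamma$.
\item For the Heisenberg group of dimension $2k+1$, this value is $k/(2k+4)$.
\end{enumerate}

Under the Type~III condition, we can identify the manifold and the limit of the flow. The constant in the curvature bound may be arbitrarily large.

\begin{Theorem}[A gap theorem for Type III flows]\label{Thm:TypeIII}
Let $(M^n,g_t)$ be a Type~III Ricci flow on a closed manifold.
\begin{enumerate}[(1)]
\item If $\liminf_{t\to\infty}\log V(t)/\log t<1/2$, then $M$ is diffeomorphic to an infranilmanifold.
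\item If $V(t)=o(t^{1/6})$, then $g_t$ converges smoothly to a flat metric as $t\to\infty$.
\end{enumerate}
\end{Theorem}

By Perelman's formulas, slow volume growth gives a weighted $L^2$ bound on the tensor $\Ric+\nabla^2f$. Such a bound does not control the distortion of distances. We show that it does control an information functional, which measures the size of $M$ at a given scale (Lemma \ref{Lm:information}). It follows that the heat flow at time $t$ mixes in a time much shorter than $t$, and this estimate replaces the curvature and diameter bounds in the rest of the argument.

\section{Preliminaries}

We collect here the facts needed later. The letters $C$ and $c$ denote positive constants which may depend on the flow and on previously fixed parameters, but not on the large time under consideration.

\subsection{Heat kernel estimates}

Let $\Box=\partial_t-\Delta_{g_t}$, let $K(x,t;y,s)$ be its heat kernel, and let $d\nu_{x,t;s}=K(x,t;\cdot,s)\,dg_s$. If $\Box\varphi=0$, then $\Box\varphi^2=-2|\nabla\varphi|^2$ and $\Box|\nabla\varphi|^2\le0$. Hence the variance of $\varphi_s$ with respect to $\nu_{x,t;s}$ equals $2\int_s^t\int|\nabla\varphi|^2d\nu_{x,t;r}\,dr$, and
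\begin{equation}\label{eq:Poincare}
2(t-s)|\nabla\varphi|^2(x,t)\le\Var_{\nu_{x,t;s}}(\varphi_s)\le2(t-s)\int|\nabla\varphi_s|^2\,d\nu_{x,t;s}.
\end{equation}
The second inequality is the Poincar\'e inequality of Hein--Naber \cite{HN14}. The first implies
\begin{equation}\label{eq:Lip}
\Lip(\varphi_t)\le(t-s)^{-1/2}\quad\text{ if }\quad 0\le\varphi_s\le1.
\end{equation}

\begin{Theorem}[{\cite[Sections 2, 3, 5]{Bam20a}}]\label{Thm:Bamler}
There is a dimensional constant $H_n$ such that, for all points $x,y$ and all $s<t$:
\begin{enumerate}[(1)]
\item the $1$-Wasserstein distance satisfies $d^{g_s}_{W_1}(\nu_{x,t;s},\nu_{y,t;s})\le d_t(x,y)$;
\item there is a point $z$, called a center of $\nu_{x,t;s}$, with $\int d_s^2(z,\cdot)\,d\nu_{x,t;s}\le H_n(t-s)$;
\item $-\int\log K(x,t;\cdot,s)\,d\nu_{x,t;s}\le\frac n2\log(4\pi e(t-s))$.
\end{enumerate}
\end{Theorem}

By \cite[Appendix A]{Bam21}, this theorem and \eqref{eq:Lip} also hold on the universal cover of $M$. The heat kernel of $M$ is the sum of the heat kernel of the cover over the deck group.

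For probability measures, let $\TV(\mu,\nu)=\sup_E|\mu(E)-\nu(E)|$, and define on $M$
\[
\mathcal D(s,t):=\max_{x,y\in M}\TV(\nu_{x,t;s},\nu_{y,t;s})\le1.
\]
This is the best constant in the inequality $\operatorname{osc}\varphi_t\le\mathcal D(s,t)\operatorname{osc}\varphi_s$ for solutions of the heat equation. Therefore
\begin{equation}\label{eq:submult}
\mathcal D(r,t)\le\mathcal D(r,s)\,\mathcal D(s,t)\quad\text{ for }\quad r<s<t.
\end{equation}

\subsection{Conjugate heat flows}

A conjugate heat flow is a family of probability measures $dm_t=e^{-f}dg_t$ whose smooth density satisfies $(-\partial_t-\Delta+R)e^{-f}=0$. For $s<t$ we have $m_s=\int\nu_{x,t;s}\,dm_t(x)$. We write $\|\cdot\|$ for the norm of $L^2(m_t)$, and
\begin{gather*}
\Ric_f=\Ric+\nabla^2f,\qquad \dv_f=\dv-\iota_{\nabla f},\qquad \Delta_f=\dv_f\circ\, d,\\
S=\int f\,dm_t,\qquad F=\int(R+|\nabla f|^2)\,dm_t.
\end{gather*}
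By \cite[Section 1]{Per02} and Jensen's inequality,
\begin{equation}\label{eq:Perelman}
S'=-F,\qquad F'=2\|{\Ric_f}\|^2,\qquad S\le\log V.
\end{equation}
Since $R\ge-\frac n{2t}$, the function $t^{-n/2}V(t)$ is nonincreasing. Since also $F'\ge\frac2nF^2$, a conjugate heat flow defined on $[0,t_1)$ satisfies
\begin{equation}\label{eq:Fbounds}
-\frac n{2t}\le F(t)\le\frac n{2(t_1-t)}.
\end{equation}
We shall sometimes pull everything back by the diffeomorphisms generated by $-\nabla f$, which replaces $\partial_t$ by $\partial_t-\mathcal L_{\nabla f}$. We call this \emph{Perelman's gauge}. In it, $m_t$ is independent of $t$ and $\partial_tg=-2\Ric_f$.

\subsection{Polynomial growth at one scale}

We need the following finitary form of Gromov's theorem, due to Shalom--Tao.

\begin{Theorem}[\cite{ST10}]\label{Thm:ST}
For each $d>0$ there is an $r_0(d)$ such that the following holds. If a group $\Gamma$ has a finite symmetric generating set $\Sigma\ni1$ with $|\Sigma^r|\le r^d$ for one integer $r\ge r_0(d)$, then $\Gamma$ is virtually nilpotent.
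\end{Theorem}

\section{The proof of Theorem \ref{Thm:nilpotent}}

\subsection{An information inequality}

Let $m_t$ be a conjugate heat flow. A \emph{partition} is a finite family $P=(\phi_i)$ of smooth positive functions on $M$ with sum $1$. With $\Ent(\phi)=\int\phi\log\big(\phi/\!\int\phi\,dm_t\big)\,dm_t$, define
\[
H(P)=\sum_i\Ent(\phi_i),\qquad I_P=\sum_i\frac{d\phi_i\otimes d\phi_i}{\phi_i},\qquad J(P)=\int\tr I_P\,dm_t.
\]
Thus $H$ is the mutual information between the point and the index $i$, and $I_P$ is the Fisher metric of the partition. (The Fisher metric of the heat kernel was used by Ge \cite{Ge26} in the study of volume growth under $\Ric\ge0$.) Given a positive function $\sigma(t)$, let
\[
\Psi_t(P)=H(P)-\sigma(t)J(P),\qquad \Phi(t)=\sup_P\Psi_t(P).
\]
On a circle of length $L\gg\sqrt\sigma$, for instance, $\Phi=\log(L/\sqrt\sigma)+O(1)$.

\begin{Lemma}\label{Lm:information}
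Suppose that $m_t$ and $\sigma$ are smooth on a compact time interval, with $\sigma>0$ and $\sigma'>0$. Then $\Phi$ is Lipschitz, and almost everywhere
\[
\Phi'\le\frac{\sigma(1+\sigma')^2}{2\sigma'}\,\|{\Ric_f}\|^2.
\]
\end{Lemma}

\begin{proof}
We work in Perelman's gauge. Then $H(P)$ does not depend on $t$, while $\partial_tJ=2\int\langle\Ric_f,I_P\rangle\,dm$ and $|\partial_tJ|+|\partial_t^2J|\le CJ$. (The constants in this proof may depend on $m_t$ and $\sigma$.) The Sobolev inequality on the closed manifold $M$ gives
\[
\Ent(\phi)\le\frac\sigma2\int\frac{|\nabla\phi|^2}\phi\,dm+C\int\phi\,dm,
\]
so $H\le\frac\sigma2J+C$. The trivial partition shows that $\Phi\ge0$. Hence the supremum may be restricted to partitions with $J\le C$. For these, the functions $t\mapsto\Psi_t(P)$ are uniformly bounded in $C^2$, so $\Phi$ is Lipschitz.

Fix $t$ and $\delta\in(0,1)$, and choose $P_0=(\phi_i)$ with $\Psi_t(P_0)\ge\Phi(t)-\delta$. Keeping the metric fixed, consider the partitions $P_r=(e^{r\Delta_f}\phi_i)$ for $r\ge0$, whose members we still denote by $\phi_i$. The Bakry--\'Emery computation \cite[Chapter 5]{BGL14} gives $\partial_rH=-J$ and
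\begin{align*}
\partial_rJ&=-2\sum_i\int\phi_i\Big(|\nabla^2\log\phi_i|^2+\Ric_f(\nabla\log\phi_i,\nabla\log\phi_i)\Big)dm\\
&\le-2\int\Big(|I_{P_r}|^2+\langle\Ric_f,I_{P_r}\rangle\Big)dm,
\end{align*}
where we used $\sum\phi_i\nabla^2\log\phi_i=-I_{P_r}$ and Jensen's inequality. The function $\Psi_t(P_r)-\delta r$ attains its maximum on $[0,\infty)$. Let $P$ be the partition at a maximum point. Then $\Psi_t(P)\ge\Phi(t)-\delta$, and since the right derivative there is nonpositive,
\[
2\sigma\int\Big(|I_P|^2+\langle\Ric_f,I_P\rangle\Big)dm\le J(P)+\delta.
\]
Consequently
\begin{align*}
\partial_t\Psi_t(P)&=-\sigma'J-2\sigma\int\langle\Ric_f,I_P\rangle\,dm\\
&\le\sigma'\delta-2\sigma\sigma'\|I_P\|^2+2\sigma(1+\sigma')\|{\Ric_f}\|\,\|I_P\|
\le\sigma'\delta+\frac{\sigma(1+\sigma')^2}{2\sigma'}\|{\Ric_f}\|^2.
\end{align*}
Finally, $\Phi(t)-\Phi(t-\eta)\le\delta+\eta\,\partial_t\Psi_t(P)+C\eta^2$ for $\eta>0$. We let $\delta\to0$ and then $\eta\to0$.
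\end{proof}

\subsection{Mixing of the heat flow}

Fix $a\in(0,1/2)$, and choose $\varepsilon,b\in(0,1/4)$ so small that
\begin{equation}\label{eq:choice}
(1+\varepsilon)(a+nb)<\tfrac12(1-2\varepsilon)(1-3b).
\end{equation}

\begin{Lemma}\label{Lm:gradient}
Suppose that $T$ is sufficiently large and $V(T)\le T^a$. Let $\tau=T^{1-b}$ and $s\in[T,2T]$. Then every smooth solution of $\Box\varphi=0$ on $M\times[s,s+\tau]$ satisfies
\[
\Lip(\varphi_{s+\tau})^2\le(1-\varepsilon)\Lip(\varphi_s)^2.
\]
\end{Lemma}

\begin{proof}
Put $t_1=s+\tau$. If the conclusion fails, we may assume that $\Lip(\varphi_s)=1$, $|\nabla\varphi|^2(z,t_1)>1-\varepsilon$, and $\varphi(z,t_1)=0$ for some $z$. Let $m_t=\nu_{z,t_1;t}$.

The density of $m_1$ lies between the minimum and the maximum of $K(\cdot,2;\cdot,1)$. Hence $S(1)\ge-C$. By the Holley--Stroock perturbation lemma \cite[Chapter 5]{BGL14}, $m_1$ also satisfies $\Ent(\phi)\le\sigma_0\int|\nabla\phi|^2/\phi\,dm_1$ with a constant $\sigma_0$ depending only on the flow. On $[1,s]$, take
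\[
\sigma(t)=\sigma_0\left(\frac{t\,t_1}{t_1-t}\right)^{1/2}.
\]
Then $\Phi(1)=0$. We estimate $\Phi(s)$ from both sides.

\medskip
\noindent\textbf{The upper bound.} We have
\[
w:=\frac\sigma{2\sigma'}=\frac{t(t_1-t)}{t_1},\qquad w\sigma'^2=\frac{\sigma_0^2\,t_1^2}{4(t_1-t)^2}.
\]
Since $(1+\sigma')^2\le1+\varepsilon+(1+\varepsilon^{-1})\sigma'^2$, Lemma \ref{Lm:information} and \eqref{eq:Perelman} give
\[
\Phi(s)\le\frac{1+\varepsilon}2\int_1^swF'\,dt+C\int_1^s\frac{t_1^2}{(t_1-t)^2}F'\,dt.
\]
Split the last integral at $t_1/2$. By \eqref{eq:Fbounds} and $F'\ge0$, it is at most $C+Ct_1^2/\tau^3\le C$. For the other integral, we use $V(s)\le2^{n/2}T^a$ to get
\begin{align*}
\int_1^swF'\,dt&=\big[wF\big]_1^s+S(s)-S(1)+\int_1^s\frac{2t}{t_1}F\,dt\\
&\le n+\log V(s)+C+n\log\frac{t_1}\tau\le(a+nb)\log T+C.
\end{align*}
Therefore
\begin{equation}\label{eq:upper}
\Phi(s)\le\tfrac12(1+\varepsilon)(a+nb)\log T+C.
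\end{equation}

\medskip
\noindent\textbf{The lower bound.} Let $\mu=(\varphi_s)_*m_s$. It has mean zero, and its variance lies in $[2\tau(1-\varepsilon),2\tau]$ by \eqref{eq:Poincare}. We use almost equality in the Poincar\'e inequality, in the spirit of Borovkov--Utev \cite{BU84}, to show that $\mu$ does not concentrate. By \eqref{eq:Poincare}, the quadratic form
\[
\mathcal Q(\psi)=2\tau\int\psi'^2\,d\mu-\Var_\mu(\psi)
\]
is nonnegative on $C^1(\mathbb R)$, and $\mathcal Q(\operatorname{id})\le2\tau\varepsilon$. Let $\chi:\mathbb R\to[0,1]$ be continuous with compact support, and let $\psi(x)=\int_{-\infty}^x\chi$. The Cauchy--Schwarz inequality for $\mathcal Q$ gives
\[
2\tau\int\chi\,d\mu-\int x\psi\,d\mu\le2\tau\left(\varepsilon\int\chi\,d\mu\right)^{1/2}\le\tau\varepsilon+\tau\int\chi\,d\mu.
\]
Since $\int x\psi\,d\mu\le\sqrt{2\tau}\int\chi\,dx$, it follows that
\begin{equation}\label{eq:nonconcentration}
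\mu(E)\le\varepsilon+2\tau^{-1/2}|E|\quad\text{ for every open }E\subset\mathbb R.
\end{equation}

Let $\rho=\sigma(s)^{1/2}\le CT^{(1+b)/4}$. Fix $\zeta\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\zeta(x-j)^2=1$, and put
\[
\phi_j=\zeta(\varphi_s/\rho-j)^2,\qquad p_j=\int\phi_j\,dm_s,\qquad N=\frac{\varepsilon\sqrt\tau}{4\rho}\ge cT^{(1-3b)/4}.
\]
At most $N$ indices have $p_j\ge1/N$, and by \eqref{eq:nonconcentration} the sum of these $p_j$ is at most $2\varepsilon$. At most two of the $\phi_j$ are nonzero at any point. Thus
\[
\sum_j\Ent(\phi_j)\ge-\sum_jp_j\log p_j-\log2\ge(1-2\varepsilon)\log N-\log2,
\]
while $\sum_j|\nabla\phi_j|^2/\phi_j\le C\rho^{-2}$. Only finitely many $\phi_j$ are not identically zero. Their convex combinations with a constant partition are positive and satisfy the same gradient bound, so by approximation
\[
\Phi(s)\ge\tfrac14(1-2\varepsilon)(1-3b)\log T-C.
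\]
For large $T$, this contradicts \eqref{eq:choice} and \eqref{eq:upper}.
\end{proof}

Since the diameter is not controlled, gradient decay does not immediately bound the oscillation of a function. That is the content of the next lemma.

\begin{Lemma}\label{Lm:mixing}
If $T$ is sufficiently large and $V(T)\le T^a$, then $\mathcal D(T,T+T^{1-b/2})\le\frac14$.
\end{Lemma}

\begin{proof}
Fix an integer $N>e^{4n+5}$, and then an integer $k$ with $2k(1-\varepsilon)^{k-1}\le\frac14(8N)^{-2}$. Let $\tau=T^{1-b}$, $\lambda=k\tau$, and $t=T+2\lambda$. For large $T$ we have $2\lambda\le T^{1-b/2}$, so by \eqref{eq:submult} it suffices to prove $\mathcal D(T,t)\le\frac14$.

Suppose this is false. By continuity, there is a path from a point $x$ to a point $y$ along which $\TV(\nu_{x,t;T},\nu_{\cdot,t;T})\le\frac14$, with equality at $y$. Choose $E$ with $\nu_{x,t;T}(E)-\nu_{y,t;T}(E)=\frac14$, and let $\varphi$ solve the heat equation with $\varphi_T=1_E$. There are points $x_1,\dots,x_N$ on the path such that the values $c_i=\varphi(x_i,t)$ differ pairwise by at least $1/(4N)$. Put $m^i_r=\nu_{x_i,t;r}$, $\bar m=\frac1N\sum m^i$, and $u_i=dm^i/d\bar m\le N$. Consider the mutual information
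\[
\mathcal I(r)=\frac1N\sum_i\int u_i\log u_i\,d\bar m_r=S(\bar m_r)-\frac1N\sum_iS(m^i_r).
\]
By \eqref{eq:Perelman} and \eqref{eq:Fbounds}, we have $\mathcal I'\le\frac n{2\lambda}+\frac n{2T}$ on $[T,T+\lambda]$. Hence $\mathcal I(T+\lambda)\le\mathcal I(T)+n$.

At time $T$ we have $\int(u_i-1)_+\,d\bar m=\TV(m^i,\bar m)\le\frac12$. Since $u\log u\le(u-1)_+(1+\log N)$ on $[0,N]$, we get
\[
\mathcal I(T)\le\tfrac12(1+\log N).
\]
On the other hand, \eqref{eq:Lip} and Lemma \ref{Lm:gradient} give $\Lip(\varphi_{T+\lambda})^2\le(1-\varepsilon)^{k-1}/\tau$. By \eqref{eq:Poincare}, the variance of $\varphi_{T+\lambda}$ with respect to $m^i_{T+\lambda}$ is at most $2k(1-\varepsilon)^{k-1}$. Thus the disjoint sets $E_i=\{|\varphi_{T+\lambda}-c_i|<1/(8N)\}$ satisfy $m^i_{T+\lambda}(E_i)\ge\frac34$. Fano's inequality \cite[Section 2.10]{CT06} now gives
\[
\mathcal I(T+\lambda)\ge\tfrac34\log N-\log2.
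\]
The three estimates for $\mathcal I$ imply $\log N<4n+5$, a contradiction.
\end{proof}

\subsection{The fundamental group}

\begin{proof}[Proof of Theorem \ref{Thm:nilpotent}]
Choose $a\in(0,1/2)$ such that $V(T)\le T^a$ for arbitrarily large $T$. For such a $T$, put
\[
t=T+T^{1-b/2},\qquad \rho=2\big(H_nT^{1-b/2}\big)^{1/2}.
\]
Let $\pi:\widetilde M\to M$ be the universal cover, with deck group $\Gamma$, heat kernel $\widetilde K$, and kernel measures $\tilde\nu$. As in \cite{Bam21}, we compare the kernels based along an orbit. Define the $\Gamma$-invariant pseudometric
\[
d^*(y,y')=d^{g_T}_{W_1}(\tilde\nu_{y,t;T},\tilde\nu_{y',t;T})\le d_t(y,y').
\]
Let $z_y$ be a center of $\tilde\nu_{y,t;T}$, and fix $x\in\widetilde M$. The ball $B_T(\pi z_y,\rho)$ has $\nu_{\pi y,t;T}$-measure at least $\frac34$. By Lemma \ref{Lm:mixing}, its $\nu_{\pi x,t;T}$-measure is at least $\frac12$, so it meets $B_T(\pi z_x,\rho)$. Therefore, for every $y$ there is a $\gamma\in\Gamma$ with $d_T(z_y,\gamma z_x)\le2\rho$, and hence with $d^*(y,\gamma x)\le3\rho$.

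Subdividing a path from $x$ to any of its translates into pieces of $g_t$-length at most $\rho$, we see that $\Gamma$ is generated by the symmetric set
\[
\Sigma=\{\gamma\in\Gamma:d^*(x,\gamma x)\le7\rho\}.
\]
Each $\gamma\in\Sigma$ satisfies $d_T(z_x,\gamma z_x)\le8\rho$, so $\Sigma$ is finite. For later use we record that, when $T$ is large and $V(T)\le T^a$,
\begin{equation}\label{eq:loops}
\pi_1(M,\pi z_x)\text{ is generated by loops of $g_T$-length at most }\sqrt T.
\end{equation}

We estimate the growth of $\Sigma$ by going back to time $0$. Let $C_0=\max K(\cdot,1;\cdot,0)$, which bounds both $K(\cdot,t;\cdot,0)$ and $\widetilde K(\cdot,t;\cdot,0)$. By Theorem \ref{Thm:Bamler}(3), the nonnegative function $\log\big(C_0/\widetilde K(x,t;\cdot,0)\big)$ has $\tilde\nu_{x,t;0}$-mean at most $\Lambda=\log C_0+\frac n2\log(4\pi et)$. The set $E$ where it is at most $4\Lambda$ therefore satisfies
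\[
\tilde\nu_{x,t;0}(E)\ge\tfrac34,\qquad \Vol_{g_0}(E)\le C_0^{-1}e^{4\Lambda}\le CT^{2n}.
\]
Let $\varphi(y,s)=\tilde\nu_{y,s;0}(E)$. By \eqref{eq:Lip}, we have $|\varphi(y,t)-\varphi(x,t)|\le T^{-1/2}d^*(x,y)$. So $\varphi(\gamma x,t)\ge\frac12$ for all $\gamma\in\Sigma^r$, where $r=\lfloor\sqrt T/(28\rho)\rfloor\ge cT^{b/4}$. Summing over the group, we obtain
\[
\tfrac12|\Sigma^r|\le\sum_{\gamma\in\Gamma}\varphi(\gamma x,t)=\int_EK(\pi x,t;\pi y,0)\,dg_0(y)\le CT^{2n}.
\]
Hence $|\Sigma^r|\le r^{9n/b}$ when $T$ is large, and Theorem \ref{Thm:ST} applies.
\end{proof}

\section{The proofs of Theorems \ref{Thm:gap} and \ref{Thm:exponent}}\label{Sec:forms}

In this section we assume $V(t)=O(t^a)$ with $a<1/2$. By Theorem \ref{Thm:nilpotent}, after passing to a finite cover, $\Gamma=\pi_1(M)$ is a lattice in the Malcev group $G$. For now, $G$ may be abelian. After increasing $a$, we may assume that $a\in(0,1/2)$ and $V(t)\le t^a$ for all large $t$. We put $\kappa=b/8$, with $b$ as in \eqref{eq:choice}.

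We shall construct a path of left-invariant metrics on $G$ whose curvature is $O(1/t)$ and whose speed is at most $2\|{\Ric_f}\|$, up to an integrable error.

\subsection{A conjugate heat flow from infinity}

Following Feldman--Ilmanen--Ni \cite{FIN05}, let $m_t$ be a conjugate heat flow on $[0,\infty)$, obtained as a subsequential limit of $\nu_{x,j;t}$ as $j\to\infty$. By \eqref{eq:Fbounds} we have $-\frac n{2t}\le F\le0$. Thus \eqref{eq:Perelman} and an integration by parts give
\begin{equation}\label{eq:energy}
\int_t^\infty\|{\Ric_f}\|^2\,ds\le\frac n{4t},\qquad \int_1^t2s\|{\Ric_f}\|^2\,ds\le\log V(t)+C.
\end{equation}

Lemma \ref{Lm:mixing} has two consequences for $m_t$. First, iterating it by means of \eqref{eq:submult}, we get for large $T$
\begin{equation}\label{eq:strongmixing}
\TV(\nu_{x,s+\ell;s},m_s)\le T^{-1}\quad\text{ for }\quad x\in M,\quad s\in[T,8T],\quad \ell=T^{1-2\kappa}.
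\end{equation}
Second, for large $t$ and every smooth function $u$,
\begin{equation}\label{eq:globalPoincare}
\Var_{m_t}(u)\le8t^{1-4\kappa}\|\nabla u\|^2.
\end{equation}
Indeed, let $\theta=t^{1-4\kappa}$, and let $u_x$ and $\Var_x$ be the mean and the variance of $u$ with respect to $\nu_{x,t+\theta;t}$. Any two of these measures dominate a common measure of mass $\frac34$, so $\frac34(u_x-u_y)^2\le2\Var_x+2\Var_y$. Hence $\Var_{m_t}(u)\le(1+\frac83)\int\Var_x\,dm_{t+\theta}(x)$, and \eqref{eq:globalPoincare} follows from \eqref{eq:Poincare}.

\subsection{Evolution of the Maurer--Cartan forms}

Let $\mathfrak g^*$ be the space of left-invariant $1$-forms on $G$. For $\xi\in\mathfrak g^*$, write its differential in a basis $(e^i)$ as
\[
\omega_\xi=\tfrac12\sum\omega_{ij}\,e^i\wedge e^j\in\Lambda^2\mathfrak g^*,\qquad \omega_{ij}=-\omega_{ji}.
\]
Since $G$ is nilpotent, the spaces $E_0=0$ and $E_k=\{\xi:\omega_\xi\in\Lambda^2E_{k-1}\}$ increase to $\mathfrak g^*$. Choose a smooth map $M\to\Gamma\backslash G$ inducing the identity of $\Gamma$, and let $\xi_0$ be the pullback of $\xi$. This identifies $E_1$ with $H^1(M;\mathbb R)$. We evolve the forms by
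\begin{equation}\label{eq:flow}
\partial_t\xi_t=d\dv\xi_t+\sum\omega_{ij}(\dv e^i_t)\,e^j_t.
\end{equation}
On $E_1$, this is the heat flow of closed forms used by Ilmanen--Knopf \cite{IK03}.

The system has a solution for all time, linear in $\xi$, by induction on $k$. Namely, for $\xi\in E_k$ the last term is already known. If $\alpha_t$ is $\xi_0$ plus its time integral, we take $\xi_t=\alpha_t+du$, where $\Box u=\dv\alpha_t$ and $u(\cdot,0)=0$. In terms of the $\mathfrak g$-valued form $\Theta$ with $\xi_t=\xi\circ\Theta$, the system reads $\partial_t\Theta=d\dv\Theta+[\Theta,\dv\Theta]$. This is an infinitesimal gauge transformation, so it preserves the Maurer--Cartan equation:
\[
d\xi_t=\tfrac12\sum\omega_{ij}\,e^i_t\wedge e^j_t.
\]
Taking the divergence of this identity, we can rewrite \eqref{eq:flow} as $\partial_t\xi_t=\Delta\xi_t-\Ric(\xi_t)-Z_\xi$, where $Z_\xi=\sum\omega_{ij}\nabla_{e^i_t}e^j_t$. Hence
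\begin{equation}\label{eq:Bochner}
\Box|\xi_t|^2=-2|\nabla\xi_t|^2-2\langle\xi_t,Z_\xi\rangle,\qquad \Box|\xi_t|\le|Z_\xi|,
\end{equation}
the latter in the weak sense. In Perelman's gauge, Cartan's formula turns \eqref{eq:flow} into
\begin{equation}\label{eq:gaugeflow}
\partial_t\xi_t=dq_\xi+Y_\xi,\qquad\text{ where }\quad q_\xi=\dv_f\xi_t,\quad Y_\xi=\sum\omega_{ij}\,q_{e^i}\,e^j_t.
\end{equation}
As the measure is fixed in this gauge, $\partial_tq_\xi=\dv_f\big(dq_\xi+Y_\xi+2\Ric_f(\xi_t)\big)$. We obtain
\begin{align}
\frac d{dt}\|\xi_t\|^2&=2\int\Ric_f(\xi_t,\xi_t)\,dm_t-2\|q_\xi\|^2+2\int\langle\xi_t,Y_\xi\rangle\,dm_t,\label{eq:A}\\
\frac d{dt}\|q_\xi\|^2&\le-\|\nabla q_\xi\|^2+\|Y_\xi+2\Ric_f(\xi_t)\|^2.\label{eq:D}
\end{align}

\begin{Lemma}\label{Lm:forms}
There are constants $t_0$ and $C$ such that, for all $\xi\in\mathfrak g^*\setminus\{0\}$, $t\ge t_0$, $s\in[t,2t]$, and $x\in M$:
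\begin{enumerate}[(1)]
\item $0<\sup_M|\xi_t|\le(1+Ct^{-\kappa})\|\xi_t\|$;
\item $C^{-1}\|\xi_t\|\le\|\xi_s\|\le C\|\xi_t\|$;
\item $\int_t^{2t}\|q_\xi\|^2\,dr\le Ct^{-\kappa}\|\xi_t\|^2$;
\item $\int_t^s\int|\nabla\xi_r|^2\,d\nu_{x,s;r}\,dr\le C\|\xi_t\|^2$;
\item $|\omega_\xi|_t\le Ct^{-1/2}\|\xi_t\|$, where $|\cdot|_t$ is the norm on $\Lambda^2\mathfrak g^*$ induced by the Euclidean norm $\xi\mapsto\|\xi_t\|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We argue by induction. Assume the lemma on $E_{k-1}$, and let $\xi\in E_k$. All times below are large, and all thresholds and constants are independent of $\xi$. With $(e^i)$ a basis of $E_{k-1}$ that is orthonormal at time $t$, define
\[
L(t)=\sup_M|\xi_t|,\qquad W(t)=|\omega_\xi|_t,\qquad Q(t)=\sum\|q_{e^i}\|^2,\qquad N(t)=\sum\|\nabla e^i_t\|^2.
\]
The last three vanish if $k=1$. By the induction hypothesis, $W$ changes by at most a bounded factor on $[t,2t]$, and $\int_t^{2t}Q\le Ct^{-\kappa}$. Together with \eqref{eq:energy}, this gives
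\begin{equation}\label{eq:p}
\int_t^{2t}p^2\,dr\le\frac Ct,\qquad\text{ where }\quad p(t):=\|{\Ric_f}\|+\sqrt{Q(t)/t}.
\end{equation}

\medskip
\noindent\textbf{Step 1. Verification of (5).} By (1) on $E_{k-1}$, the matrix $U=(\langle e^i_t,e^j_t\rangle)$ satisfies $0\le U\le(1+Ct^{-\kappa})\operatorname{Id}$. Its mean is $\operatorname{Id}$, so $\int|U-\operatorname{Id}|\,dm_t\le Ct^{-\kappa}$. It follows that $\|d\xi_t\|^2\ge\frac12W^2$. Integrating by parts, we also have
\[
\|d\xi_t\|^2\le\|\xi_t\|\,\|\dv_fd\xi_t\|\le C\|\xi_t\|\,W\sqrt{N+Q}.
\]
Hence
\begin{equation}\label{eq:W}
W\le C\|\xi_t\|\sqrt{N+Q}.
\end{equation}
The weighted Bochner formula for a $1$-form $\alpha$ reads
\[
\|\nabla\alpha\|^2=\|d\alpha\|^2+\|\dv_f\alpha\|^2-\int\Ric_f(\alpha,\alpha)\,dm_t.
\]
With (1) and (5) on $E_{k-1}$, it gives $N\le C/t+Q+C\|{\Ric_f}\|$. Thus, for fixed $\delta\in(0,1)$ and $t$ large depending on $\delta$,
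\[
\int_t^{(1+\delta)t}(N+Q)\,dr\le C\sqrt\delta,
\]
with $C$ independent of $\delta$. Choose $s\in[t,(1+\delta)t]$ at which $N+Q\le C/(\sqrt\delta\,t)$. By \eqref{eq:Bochner},
\[
\|\xi_s\|\le\|\xi_t\|+CW(t)\int_t^s\sqrt N\,dr\le\|\xi_t\|+C\delta^{3/4}t^{1/2}W(t).
\]
Applying \eqref{eq:W} at time $s$, we obtain $W(t)\le C\delta^{-1/4}t^{-1/2}\|\xi_t\|+C\delta^{1/2}W(t)$. Fixing $\delta$ small proves (5).

\medskip
\noindent\textbf{Step 2. Pointwise estimates.} Let $s\in[t,2t]$. By (1), (2), and (4) on $E_{k-1}$ and by Step 1,
\[
\int_t^s\!\int|Z_\xi|\,d\nu_{x,s;r}\,dr\le CW(t)\sqrt{s-t}\le C\sqrt{\frac{s-t}t}\,L(t).
\]
Integrating \eqref{eq:Bochner} against $\nu_{x,s;r}$, we get
\begin{equation}\label{eq:pointwise}
|\xi_s|(x)\le\int|\xi_t|\,d\nu_{x,s;t}+C\sqrt{\frac{s-t}t}\,L(t).
\end{equation}
In particular $L(s)\le CL(t)$. The first formula in \eqref{eq:Bochner} then bounds the integral in (4) by $CL(t)^2$, so (4) will follow from (1).

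\medskip
\noindent\textbf{Step 3. Polynomial bounds.} Fix a norm $|\cdot|$ on $\mathfrak g^*$. We claim that
\begin{equation}\label{eq:polynomial}
t^{-C}|\xi|\le L(t)\le t^C|\xi|.
\end{equation}
The upper bound follows by iterating $L(s)\le CL(t)$.

For the lower bound, first let $k=1$. A nonzero integral class has a nonzero integer period on one of the loops in \eqref{eq:loops}, so it has $L(t)\ge t^{-1/2}$. By Minkowski's theorem, the symmetric convex set $\{\xi\in E_1:\sup|\xi_t|<1\}$ has volume at most $Ct^{\dim E_1/2}$. It contains a fixed ball, because $L$ is nonincreasing on $E_1$ by \eqref{eq:Bochner}. Its diameter is therefore at most $Ct^{\dim E_1/2}$, which proves the claim.

If $k>1$, write $\xi=\xi'+\xi''$, with $\xi'\in E_1$ and $\xi''$ in a fixed complement of $E_1$ in $E_k$. The map $\xi''\mapsto\omega_{\xi''}=\omega_\xi$ is injective. So Step 1 and (2) on $E_{k-1}$ give $L(t)\ge t^{-C}|\xi''|$. The case $k=1$ and the upper bound give $L(t)\ge t^{-C}|\xi'|-t^C|\xi''|$. These two inequalities imply \eqref{eq:polynomial}.

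\medskip
\noindent\textbf{Step 4. Verification of (1)--(3).} Write $A(t)=\|\xi_t\|^2$ and $D(t)=\|q_\xi\|^2$. Let $T$ be large, $\ell=T^{1-2\kappa}$, and $s\in[T,6T]$. On $[s,8T]$ we have $L\le CL(s)$ and $\|Y_\xi\|\le CW\sqrt Q\le C\sqrt A\,p$. Since $q_\xi$ has mean zero, \eqref{eq:A}, \eqref{eq:D}, and \eqref{eq:globalPoincare} give
\[
|A'+2D|\le CL(s)^2p,\qquad D'\le-cT^{4\kappa-1}D+CL(s)^2p^2.
\]
By \eqref{eq:p}, we have $\int_s^{s+4\ell}p\le CT^{-\kappa}$. The first inequality shows that $\int_s^{s+\ell}D\le CL(s)^2$, so $D\le CL(s)^2/\ell$ at some time in $[s,s+\ell]$. Integrating the second inequality from that time on, we get
\begin{equation}\label{eq:intD}
\int_{s+\ell}^{8T}D\,dr\le CT^{-2\kappa}L(s)^2.
\end{equation}
Hence the oscillation of $A$ on $[s+\ell,s+4\ell]$ is at most $CT^{-\kappa}L(s)^2$. For $t\in[s+2\ell,s+4\ell]$, the estimates \eqref{eq:pointwise} and \eqref{eq:strongmixing} give $L(t)\le A(t-\ell)^{1/2}+CT^{-\kappa}L(s)$. Therefore
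\begin{equation}\label{eq:window}
L(t)^2\le A(t')+CT^{-\kappa}L(s)^2\quad\text{ for all }\quad t,t'\in[s+2\ell,s+4\ell].
\end{equation}

Call $s$ \emph{good} if $L(s)^2\le2L(s+2\ell)^2$. In that case, \eqref{eq:window} with $t=s+2\ell$ shows that
\begin{equation}\label{eq:good}
L(s)^2\le2L(s+2\ell)^2\le4A(t')\quad\text{ for all }\quad t'\in[s+2\ell,s+4\ell].
\end{equation}
Since $A\le L^2$, it follows that $s+2\ell$ is also good. One of the times $s_i=T+2i\ell$ in $[T,3T/2]$ must be good. Otherwise $L^2$ would decrease by a factor $2^{-cT^{2\kappa}}$, contradicting \eqref{eq:polynomial}. Thus all $s_i\in[3T/2,6T]$ are good, and the corresponding intervals $[s_i+2\ell,s_i+4\ell]$ cover $[2T,4T]$.

Now \eqref{eq:window} with $t=t'$ and \eqref{eq:good} prove (1) on $[2T,4T]$. Next, \eqref{eq:intD} and \eqref{eq:good} with $t'=2T$ prove (3) for $t=2T$. The upper bound in (2) follows from (1) and Step 2. Finally, (1) and \eqref{eq:A} give $A'\ge-CpA-2D$. Since $\int_t^{2t}p\le C$, the lower bound in (2) follows from (3) and Gronwall's inequality.
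\end{proof}

\subsection{Comparison with left-invariant metrics}

\begin{proof}[Proof of Theorem \ref{Thm:exponent}]
For $t\ge t_0$, let $h_t$ be the left-invariant metric on $G$ whose dual norm is $\xi\mapsto\|\xi_t\|$. We give the space of inner products on $\mathfrak g$ its usual symmetric metric, in which a path has speed $|h_t'|_{h_t}$. The distance from $h$ to $h(e^X\cdot,\cdot)$, for $h$-symmetric $X$, is then $|X|$. Passing to dual inner products is an isometry.

Let $(e^i)$ be a basis of $\mathfrak g^*$ that is orthonormal at time $t$, and let $Q=\sum\|q_{e^i}\|^2$. By Lemma \ref{Lm:forms}(1), the matrix $\big(\Ric_f(e^i_t,e^j_t)\big)$ has Hilbert--Schmidt norm at most $(1+Ct^{-\kappa})|{\Ric_f}|$ at each point. Polarizing \eqref{eq:A} and using Lemma \ref{Lm:forms}(5), we find
\[
|h_t'|_{h_t}\le2\|{\Ric_f}\|+C\Big(t^{-\kappa}\|{\Ric_f}\|+Q+\sqrt{Q/t}\Big).
\]
By \eqref{eq:energy} and Lemma \ref{Lm:forms}(2),(3), the integral of the last term over $[t,2t]$ is $O(t^{-\kappa/2})$. So this term is integrable on $[t_0,\infty)$. Write $h_t=h(e^X\cdot,\cdot)$, where $h$ is the metric in the statement. The Cauchy--Schwarz inequality and \eqref{eq:energy} give
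\begin{equation}\label{eq:distance}
|X|\le2\int_1^t\|{\Ric_f}\|\,ds+C\le\big(2\log t\,(\log V(t)+C)\big)^{1/2}+C.
\end{equation}

To bound $|X|$ from below, we use the convexity that underlies Lauret's variational approach to nilmanifolds \cite{La01}. Take an $h$-orthonormal basis of eigenvectors of $X$, with eigenvalues $x_i$ and structure constants $c_{ij}^k$. The curvature formulas for a nilpotent group read
\begin{equation}\label{eq:nil}
R_{h_t}=-\frac14\sum_{i,j,k}(c_{ij}^k)^2e^{x_k-x_i-x_j},\qquad \langle\Ric_h,X\rangle=\frac14\sum_{i,j,k}(c_{ij}^k)^2(x_k-x_i-x_j).
\end{equation}
In particular $|R_h|=\frac14\sum(c_{ij}^k)^2>0$, and Jensen's inequality yields
\[
\log\frac{|R_{h_t}|}{|R_h|}\ge\frac{\langle\Ric_h,X\rangle}{|R_h|}\ge-\frac{|X|}{\sqrt{2v(h)}}.
\]
On the other hand, $|R_{h_t}|=\frac12\sum|\omega_{e^i}|_t^2\le C/t$ by Lemma \ref{Lm:forms}(5). Hence $|X|\ge\sqrt{2v(h)}\log t-C$. Combining this with \eqref{eq:distance} and squaring, we conclude that
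\[
\log V(t)\ge v(h)\log t-C.
\]

It remains to show that $v(h)\ge\frac16$. The second formula in \eqref{eq:nil} holds for every symmetric $X$. If $c_{ij}^k\ne0$, then $i\ne j$, and so $|x_k-x_i-x_j|\le\sqrt3\,|X|$. Taking $X=\Ric_h$ gives $|{\Ric_h}|\le\sqrt3\,|R_h|$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:gap}]
By Theorem \ref{Thm:nilpotent}, the group $\pi_1(M)$ is virtually nilpotent. If its Malcev group were not abelian, Theorem \ref{Thm:exponent} would give $V(t)\ge ct^{1/6}$, contrary to the assumption.
\end{proof}

\section{The proof of Theorem \ref{Thm:TypeIII}}

For (1), choose $a\in(0,1/2)$ and arbitrarily large $T$ with $V(T)\le T^a$. Let $\theta=T^{1-b/2}$. On $[T,T+\theta]$, the Type~III bound and the Laplacian comparison theorem give
\[
\Box d_t^2(x,\cdot)\ge-2n-CT^{-1}d_t^2(x,\cdot)
\]
in the weak sense. Integrating against $\nu_{x,T+\theta;t}$, we get $\int d_T^2(x,\cdot)\,d\nu_{x,T+\theta;T}\le C\theta$. Thus $B_T(x,C\sqrt\theta)$ has $\nu_{x,T+\theta;T}$-measure at least $\frac34$ for every $x$. By Lemma \ref{Lm:mixing}, any two of these balls meet, so
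\begin{equation}\label{eq:diameter}
\diam(M,g_T)^2\le CT^{1-b/2}.
\end{equation}
Therefore $\diam^2\cdot\max|{\Rm}|$ tends to zero along a sequence of times. By the theorem of Gromov \cite{Gr78} and Ruh \cite{Ru82}, $M$ is diffeomorphic to an infranilmanifold.

For (2), part (1) and Theorem \ref{Thm:gap} show that a finite cover of $M$ is a torus. It suffices to prove convergence on this cover. Then $G=\mathbb R^n$, the forms of Section \ref{Sec:forms} are closed, and \eqref{eq:diameter} holds at all large times. Given a large $s$, choose a basis $e^1,\dots,e^n$ of $\mathfrak g^*$ that is orthonormal at time $s$, and put
\[
U_t=\big(\langle e^i_t,e^j_t\rangle\big),\qquad \delta(s)=\max_M|U_s-\operatorname{Id}|,\qquad \theta=s^{1-b/2}.
\]
We use the Hilbert--Schmidt norm, so $\delta(s)$ does not depend on the basis.

By Lemma \ref{Lm:forms}, we have $|e^i_t|\le C$ on $[s/2,2s]$. Shi's estimates and the standard Bernstein estimates then give $|\nabla^ke^i_t|\le C_ks^{-k/2}$ on $[s,2s]$. In particular $|\nabla U|\le Cs^{-1/2}$ and $|\partial_tU|\le C/s$. Since $U_s$ has mean $\operatorname{Id}$, \eqref{eq:diameter} shows that $U=\operatorname{Id}+O(s^{-b/4})$ on $M\times[s,s+\theta]$. Locally, the $e^i_t$ are therefore the differentials of coordinates in which the inverse metric is $U$. Consequently
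\begin{equation}\label{eq:coordinates}
|\nabla e^i_t|\le C|\nabla U|,\qquad |{\Rm}|\le C\big(|\nabla^2U|+|\nabla U|^2\big).
\end{equation}

By \eqref{eq:Bochner}, we now have $|\Box U|\le C|\nabla U|^2$, and hence $\Box|U-\operatorname{Id}|^2\le-|\nabla U|^2$. For $t\in[s,s+\theta]$, it follows that $|U_t-\operatorname{Id}|\le\delta(s)$ and $\int_s^t\int|\nabla U|^2d\nu_{x,t;r}\,dr\le\delta(s)^2$. Thus
\[
U_t(x)=\int U_s\,d\nu_{x,t;s}+O(\delta(s)^2),\qquad \int U_t\,dm_t=\operatorname{Id}+O(\delta(s)^2).
\]
So replacing the basis by one that is orthonormal at time $t$ need only change $U_t$ by $O(\delta(s)^2)$. This gives $\delta(t)\le2\delta(s)$. By Lemma \ref{Lm:mixing}, we also have $\TV(\nu_{x,s+\theta;s},m_s)\le\frac14$, whence
\[
\delta(s+\theta)\le\tfrac12\delta(s)+C\delta(s)^2\le\tfrac34\delta(s).
\]
Iterating, we obtain $\delta(s)\le C\exp(-cs^{b/2})$.

Since $|\nabla^3U_s|\le C$, interpolation along geodesics gives $|\nabla U_s|+|\nabla^2U_s|\le C\delta(s)^{1/3}$. By \eqref{eq:coordinates}, the curvature decays faster than every power of the time, and by Shi's estimates so do its covariant derivatives. Hence $g_t$ converges smoothly, and its limit is flat. \qed

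\end{document}
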